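\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\OL}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\proof}{\noindent\textbf{Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\title{A self-correcting sampling and the optimal order of convergence
of the Glimm scheme for nonlinear hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u_t+F(u)_x=0$ be a strictly hyperbolic $N\times N$ system, with data of
small total variation. The known $L^1$ error bound for the Glimm scheme with
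mesh $\eps$ is $o(1)\sqrt\eps\,|\log\eps|$. We construct one random sampling
sequence for which the expected error is
$\OL(1)\,\eps^{3/4}|\log\eps|^{5/2}$, for every system with genuinely
nonlinear or linearly degenerate fields, uniformly in the data. No sampling
gives an exponent larger than $3/4$, even for Burgers' equation. The
assumption on the fields cannot be dropped: for a $3\times3$ system with two
transversal inflection manifolds, no sampling, deterministic or random, gives
a worst-case expected error of smaller order than $\sqrt\eps$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the accuracy of Glimm's random choice method for the
initial value problem
\begin{equation}\label{cp}
 u_t+F(u)_x=0,\qquad u(0,x)=\bar u(x).
\end{equation}
The flux $F$ is smooth on a neighborhood $\Omega$ of a state $u^*\in\R^N$.
The matrix $DF(u)$ has real eigenvalues $\lambda_1(u)<\dots<\lambda_N(u)$,
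with right eigenvectors $r_k(u)$. After a linear change of the variables
$t,x$, all eigenvalues lie in $]0,1[$. We take data in the set
$$
 \mathcal D_\delta\doteq\big\{\bar u:\ \|\bar u-u^*\|_{L^\infty}
 +\mathrm{Tot.Var.}(\bar u)\le\delta\big\},
$$
with $\delta$ small. We write $S_t\bar u$ for the vanishing viscosity
solution of \eqref{cp}, constructed by Bianchini and Bressan \cite{BB}.

The $k$-th field is \emph{genuinely nonlinear} (GNL) if the set
$\mathcal M_k\doteq\{\nabla\lambda_k\cdot r_k=0\}$ is empty, and
\emph{linearly degenerate} (LD) if $\mathcal M_k=\Omega$. Two structural
assumptions will appear below. The first is that of Lax \cite{Lax}, and the
second is the one made in \cite{AM}.
\begin{description}
\item[\rm(L)] Every field is GNL or LD.
\item[\rm(H)] For every other field, $\mathcal M_k$ is a finite union of
smooth hypersurfaces, on which
$\nabla(\nabla\lambda_k\cdot r_k)\cdot r_k\ne0$.
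\end{description}

The Glimm scheme \cite{G} is determined by a mesh size
$\Delta t=\Delta x=\eps$ and by a \emph{sampling sequence}
$\theta_0,\theta_1,\ldots\in[0,1[$. Starting from $u^\eps(0-,\cdot)=\bar u$,
one sets
$$
 u^\eps(i\eps,x)=u^\eps\big(i\eps-,(j+\theta_i)\eps\big),
 \qquad j\eps\le x<(j+1)\eps,
$$
and solves the resulting Riemann problems exactly until time $(i+1)\eps$. All
functions are taken right continuous in $x$.

Glimm proved convergence for independent uniform samples, and Liu \cite{Liu}
for every equidistributed sequence. For scalar equations and independent
uniform samples, Lucier \cite{Lu} bounded the expected error by
$\OL(1)\sqrt\eps$. For systems satisfying (L), and sequences of low
discrepancy, Bressan and Marson \cite{BM} proved that
\begin{equation}\label{old}
 \|u^\eps(T)-S_T\bar u\|_{L^1}=o(1)\cdot\sqrt\eps\,|\log\eps|.
\end{equation}
Ancona and Marson \cite{AM}, and independently Hua, Jiang and Yang
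\cite{HJY}, obtained \eqref{old} under (H). General strictly hyperbolic
systems were considered in \cite{AM2}. A proof of \eqref{old} for them was
given by Modena and Bianchini \cite{MB}, on the basis of the quadratic
estimate of \cite{BMo}; see \cite{BaM} for a recent account of that estimate.

These works enlarge the class of systems and keep the exponent $1/2$. Here we
ask which exponent the scheme can reach when the sampling is chosen as well
as possible. Our main result is as follows.

\begin{theorem}\label{main}
There is a random sampling sequence, whose law does not depend on $F$,
$\bar u$, $T$ or $\eps$, with the following property. If the system satisfies
{\rm(L)}, then there are $\delta,C>0$ such that, for all
$\bar u\in\mathcal D_\delta$ and $0<2\eps\le T$,
\begin{equation}\label{new}
 \E\,\sup_{0\le t\le T}\|u^\eps(t)-S_t\bar u\|_{L^1}
 \le C\,\eps^{3/4}\,T^{1/4}\Big(\log\frac T\eps\Big)^{5/2}.
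\end{equation}
\end{theorem}

The next theorem shows that the exponent cannot be raised, and that (L)
cannot be omitted.

\begin{theorem}\label{lower}
Fix $T>0$ and a small $\delta>0$. There is $c>0$ such that the following
holds for all small $\eps$ and for every deterministic or random sampling
sequence, which may depend on $\eps$.
\begin{enumerate}
\item[\rm(i)] For Burgers' equation, with $u^*=1/2$, some
$\bar u\in\mathcal D_\delta$ satisfies
$$\E\,\|u^\eps(T)-S_T\bar u\|_{L^1}\ge c\,\eps^{3/4}.$$
\item[\rm(ii)] For the analytic $3\times3$ system \eqref{ex}, with $u^*=0$,
some $\bar u\in\mathcal D_\delta$ satisfies
$$\E\,\|u^\eps(T)-S_T\bar u\|_{L^1}\ge c\,\eps^{1/2}.$$
These data take values in a compact set, independent of $\eps$, inside a
domain where {\rm(H)} holds.
\end{enumerate}
\end{theorem}

Thus the optimal exponent is $3/4$ for the class of systems satisfying (L).
In view of \eqref{old}, it is $1/2$ for the class of all strictly hyperbolic
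systems.

\begin{remark}\rm
Theorem \ref{main} needs (L) only near $u^*$. It therefore applies to every
smooth strictly hyperbolic system for $u^*$ in an open dense set, and under
(H) for every $u^*$ off the inflection hypersurfaces. Unlike \eqref{old}, it
is a bound on the mean error for each datum. By the Borel--Cantelli lemma,
for a given $\bar u$ almost every realization gives the error
$o(\eps^{3/4}|\log\eps|^4)$ along $\eps=2^{-j}$.

Two questions remain open. We do not know whether a logarithm is needed in
\eqref{new}. Also, the data in Theorem \ref{lower}(ii) contain a wave that
crosses two inflection hypersurfaces, and we do not determine the optimal
exponent when the waves meet only one.
\end{remark}

The proofs of \eqref{old} split $[0,T]$ into about $\eps^{-1/2}$ intervals and
add the errors made on each. We exploit cancellations among these errors. In
the sequence of Section \ref{sec:seq}, each block of samples is slightly
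biased so as to compensate the fluctuation of the previous block. The main
difficulty is that the speed of a wave depends on the earlier samples, and so
may be correlated with this bias. In Section \ref{sec:pred} we show that,
under (L), the speeds can be predicted three blocks in advance. The position
error of a wave is then close to a martingale. In Section \ref{sec:end} we
move every front back by its position error, and compare the resulting
function with the exact solution. Both steps rest on a bound for the time
that waves spend near each other, proved in Section \ref{sec:pot}. Theorem
\ref{lower} is proved in Section \ref{sec:low}.

Several ideas come from earlier work. We use Liu's wave tracing \cite{Liu},
in a continuous form close to \cite{BMo}. The comparison with a piecewise
constant function through the semigroup follows \cite{BM}. The potential
\eqref{psi} is modeled on the functionals used by Bressan and Yang \cite{BY}
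for viscous approximations. Small adaptive biases were used to reduce
discrepancy in \cite{DFGR}, and the exponent $3/4$ is familiar from the
discrepancy of planar point sets with respect to discs \cite{Beck}. The lower
bounds use Bakhvalov's device of averaging over the data \cite{Bak}.

\section{Preliminaries}\label{sec:pre}

Until the end of Section \ref{sec:end} we assume (L). The letters $C,c$
denote positive constants depending only on $F$. We shrink $\Omega$ so that
the characteristic and shock speeds of the different families lie in disjoint
compact subintervals of $]0,1[$.

Let $T_k[u](s)$ be the Lax curves, which are $C^2$. For a GNL family we use
the parametrization $\lambda_k(T_k[u](s))=\lambda_k(u)+s$, with
$\nabla\lambda_k\cdot r_k=1$. Then $s>0$ gives a \emph{rarefaction}, and
$s<0$ gives a \emph{shock} of speed $\lambda_k(u)+s/2+\OL(s^2)$. For an LD
family, $T_k$ is the flow of $r_k$, and we speak of a \emph{contact}.

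On functions of small variation, $S$ is a uniformly Lipschitz semigroup in
the $L^1$ distance, with propagation speeds in $[0,1]$. Every Lipschitz curve
$v$ in its domain satisfies \cite[Theorem 2.9]{Br}
\begin{equation}\label{errf}
 \|v(T)-S_Tv(0)\|_{L^1}\le C\int_0^T
 \liminf_{h\to0+}\frac{\|v(t+h)-S_hv(t)\|_{L^1}}h\,dt .
\end{equation}
If $v$ is piecewise constant, the integrand is a sum over the jumps. Suppose
that a jump has speed $\mu$ and joins $u+\mathbf e$ to
$T_k[u](s)+\mathbf e$. Let $\lambda$ be any speed of the wave
$(u,T_k[u](s))$. The right state of the jump differs from
$T_k[u+\mathbf e](s)$ by $\OL(|s||\mathbf e|)$. Hence the jump contributes at
most
\begin{equation}\label{local}
 C|s|\big(|\mathbf e|+|\mu-\lambda|\big),\qquad
 \text{plus $Cs^2$ in the case of a rarefaction.}
\end{equation}

By rescaling we take $\eps=1$. We write $u^t$ for the Glimm solution at the
integer time $t$, after sampling, and assume for now that $u^0$ has finitely
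many jumps. A \emph{front} $\alpha$ at time $t$ is a shock, a contact or a
whole rarefaction fan in one of the Riemann problems of $u^t$. It has a node
$x_\alpha\in\mathbb Z$, a size $s_\alpha$, and left and right states
$u_\alpha^\mp$. Fronts are ordered by node, and then by family.

At time $t+1$ two groups arrive at the node $j$. The first, with sizes
$s'_k$, is the part of the Riemann solution at $j-1$ that is faster than
$\theta_{t+1}$. The second, with sizes $s''_k$, is the part of the Riemann
solution at $j$ that is not faster than $\theta_{t+1}$. Two fronts
\emph{approach} if the left one has the larger family, or if they have the
same GNL family and one is a shock. Let $D$ be the sum of $|s'_is''_k|$ over
the approaching pairs at the node. Let $Q_0$ be the sum of
$|s_\alpha s_\beta|$ over the approaching pairs at time $0$. If $s_k$ are the
outgoing sizes, Glimm's estimates \cite{G,Br} read
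\begin{equation}\label{glimm}
 \sum_k|s_k-s'_k-s''_k|\le CD,\qquad
 \sum_{\text{all nodes and times}}D\le 2Q_0 .
\end{equation}

We regard each front $\alpha$ as an ordered continuum of \emph{waves},
identified with $]0,|s_\alpha|[$ with Lebesgue measure. These waves have the
family of $\alpha$ and the sign of $s_\alpha$. At a node, for each $k$, we
place the waves of $s'_k$ before those of $s''_k$. If their signs differ, the
two adjacent portions of length $\min\{|s'_k|,|s''_k|\}$ are
\emph{cancelled} in pairs, matched by reflection. We then \emph{delete} or
\emph{create} waves at the right end, of total measure $|s_k-s'_k-s''_k|$, so
as to obtain the size $s_k$. A wave \emph{dies} when it is cancelled or
deleted.

A wave is labelled by its time, node, family and position in the front at
birth. The space of labels therefore does not depend on the samples. Let
$W_t$ be the set of waves alive at time $t$, and let $W=\bigcup_tW_t$. By
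\eqref{glimm}, the created and the deleted waves have measure at most $CQ_0$.
In particular $|W|\le1$ if $\delta$ is small.

Let $w\in W_t$ have position $\xi$ in the $k$-front $\alpha$, and put
$x_t(w)=x_\alpha$. If $\alpha$ is a shock, let $\lambda_t(w)$ be its speed.
Otherwise put $U_t(w)=T_k[u_\alpha^-](\xi\,\mathrm{sgn}\,s_\alpha)$ and
$\lambda_t(w)=\lambda_k(U_t(w))$. The node at which $w$ arrives, whether or
not it dies there, is
\begin{equation}\label{move}
 x_{t+1}(w)=x_t(w)+\one_{\{\theta_{t+1}<\lambda_t(w)\}} .
\end{equation}
Waves of one family keep their order. Two waves in one shock stay together as
long as both live. If $i>k$, every $i$-wave moves whenever some $k$-wave
does. We put $\lambda_t(w)=0$ for $w\notin W_t$, and define the
\emph{position error}
$$
 Z_t(w)\doteq\sum_{\tau<t}
 \big(\one_{\{\theta_{\tau+1}<\lambda_\tau(w)\}}-\lambda_\tau(w)\big).
$$

Given a smooth map $\Phi$ on $\Omega$, set
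$$
 \rho_t(w)\doteq
 \begin{cases}
 \big(\Phi(u_\alpha^+)-\Phi(u_\alpha^-)\big)/|s_\alpha|
   &\text{if $w$ lies in a shock $\alpha$},\\
 \mathrm{sgn}(s_\alpha)\,(D\Phi\,r_k)(U_t(w))
   &\text{if $w$ lies in another $k$-front $\alpha$},\\
 0&\text{if }w\notin W_t.
 \end{cases}
$$
If the waves are placed at positions $y:W_t\to\R$, we obtain the profile
$$
 \Phi_t[y](x)\doteq\Phi(u^0(-\infty))
 +\int_{W_t}\rho_t(w)\,\one_{\{y(w)\le x\}}\,dw .
$$
Thus $\Phi_t[x_t]=\Phi(u^t)$.

\begin{lemma}\label{rep}
Let $y$ and $y'$ be defined on $W_t$ and $W_{t+1}$, and differ from $x_{t+1}$
by at most $\eta$. Then
\begin{equation}\label{rep1}
 \big\|\Phi_t[y]-\Phi_{t+1}[y']\big\|_{L^1}\le
 C\int_{W_t\cap W_{t+1}}|y-y'|\,dw+\eta\int|\rho_{t+1}-\rho_t|\,dw .
\end{equation}
If all the $\rho_t$ vanish outside a set $X\subset W$, then
\begin{equation}\label{rep2}
 \sum_t\int|\rho_{t+1}-\rho_t|\,dw\le C(Q_0+|X|).
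\end{equation}
Here $C$ depends also on $\Phi$.
\end{lemma}

\proof
By the definition of the scheme, both $\Phi_t[x_{t+1}]$ and
$\Phi_{t+1}[x_{t+1}]$ equal $\Phi(u^{t+1})$. Subtracting them from
$\Phi_t[y]$ and $\Phi_{t+1}[y']$, respectively, we get \eqref{rep1}.

Births and deaths contribute at most $C|X|$ to \eqref{rep2}. Consider a
surviving wave of a group $s'_k$. Its distance from the left end of the group
does not change. The left state of the group changes by
$\OL(\sum_{i<k}|s''_i|+D)$, and its size by $\OL(|s''_k|+D)$. The size
affects $\rho$ only if $s'_k$ is a shock, in which case $|s'_ks''_k|\le D$.
So these waves contribute $\OL(D)$. For $s''_k$ we argue from the right end,
the distance to which changes by $\OL(D)$. Now sum and use \eqref{glimm}.
\qed

\section{A self-correcting sampling sequence}\label{sec:seq}

We first construct a sequence adapted to $n^2$ time steps, where $n$ is a
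large integer. Given a large absolute constant $K$, put
$$
 m\doteq\Big\lfloor\frac n{K\log n}\Big\rfloor,\qquad
 \zeta\doteq\frac n{\sqrt m},\qquad
 \omega(r)\doteq\frac12\min\big\{r,\sqrt{r/m}\big\}.
$$
Thus $\zeta$ is of order $\sqrt{n\log n}$. Let $\Pi$ denote piecewise affine
interpolation on $[0,1]$ at the points $i/m$. Let $\F_t$ be the
$\sigma$-algebra generated by $\theta_1,\dots,\theta_t$, and let
$B_b\doteq\{bn,\dots,(b+1)n-1\}$ be the $b$-th \emph{block}.

We proceed by induction on $b$, starting from $g_0=0$. Conditionally on
$\F_{bn}$, the points $\theta_{t+1}$, $t\in B_b$, are independent, with
distribution function $\lambda+g_b(\lambda)$. Set
\begin{equation}\label{defh}
 e_t(\lambda)\doteq\one_{\{\theta_{t+1}<\lambda\}}-\lambda-g_b(\lambda)
 \quad(t\in B_b),\qquad
 h_{b+1}\doteq-\frac1n\sum_{t\in B_b}\Pi e_t .
\end{equation}
We take $g_{b+1}=h_{b+1}$ if this function has modulus of continuity
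$\omega$, and $g_{b+1}=0$ otherwise. In either case $g_{b+1}$ vanishes at $0$
and $1$, and has Lipschitz constant at most $1/2$. So the construction can be
continued, and
\begin{equation}\label{dens}
 \text{given $\F_t$, the point $\theta_{t+1}$ has a density with values in
 $[1/2,3/2]$.}
\end{equation}
Moreover $\E[e_t(\lambda)\,|\,\F_t]=0$ and $n|g_b|\le\zeta/2$.

\begin{lemma}\label{conc}
\begin{enumerate}
\item[\rm(a)] With probability at least $1-n^{-9}$, one has $g_b=h_b$ for all
$1\le b\le n$.
\item[\rm(b)] Let $\mu_\tau\in[0,1]$ be $\F_\tau$-measurable. Given
$\F_{t_0}$, with probability at least $1-n^{-10}$ one has, for all
$t_0\le t\le t_0+3n$,
$$
 \Big|\sum_{t_0\le\tau<t}e_\tau(\mu_\tau)\Big|\le\zeta,\qquad
 \Big|\sum_{t_0\le\tau<t}
 \big(\one_{\{\theta_{\tau+1}<\mu_\tau\}}-\mu_\tau\big)\Big|\le3\zeta .
$$
\item[\rm(c)] Given $\F_{t_0}$, with probability at least $1-n^{-8}$ one has,
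for all $\lambda\in[0,1]$ and $t_0\le t\le t'\le t_0+3n$,
$$
 \Big|\sum_{t\le\tau<t'}
 \big(\one_{\{\theta_{\tau+1}<\lambda\}}-\lambda\big)\Big|\le8\zeta .
$$
\end{enumerate}
\end{lemma}

\proof
Let $\lambda,\mu$ be interpolation points at distance $r\ge1/m$. Given
$\F_{bn}$, the number $n(h_{b+1}(\lambda)-h_{b+1}(\mu))$ is a sum of $n$
independent centered variables, bounded by $1$ and of variance at most
$3r/2$. By Bernstein's inequality,
$|h_{b+1}(\lambda)-h_{b+1}(\mu)|\le\frac16\sqrt{r/m}$, except with
probability $2e^{-cn/m}\le n^{-13}$. Suppose that this holds for all such
pairs. Then the slopes of $h_{b+1}$ are at most $1/6$ in absolute value. Its
increment over any interval of length $r\ge1/m$ is at most
$\frac16\sqrt{r/m}+\frac1{3m}\le\omega(r)$. This proves (a).

By the maximal Azuma inequality, the first bound in (b) fails with
probability at most $2e^{-\zeta^2/6n}\le n^{-10}$. The second follows from
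the first, since $n|g_b|\le\zeta/2$. For (c), apply (b) to the constants
$i/n$ and use monotonicity in $\lambda$.
\qed

\section{An interaction potential for nearby waves}\label{sec:pot}

\begin{definition}
Let $\alpha,\beta$ be fronts at time $t$, possibly equal. We call $\beta$ a
\emph{companion} of $\alpha$, except when $\beta=\alpha$ is a shock, or when
both belong to the same LD family. We set
$$
 V_\alpha(r)\doteq\sum_{\substack{\beta\text{ companion of }\alpha\\
 |x_\beta-x_\alpha|\le r}}|s_\beta|,\qquad
 \PP_t(r)\doteq\sum_\alpha|s_\alpha|\,V_\alpha(r).
$$
\end{definition}

The only property of the samples used in this section is \eqref{dens}.

\begin{proposition}\label{near}
For every $r\ge1$ one has $\ \E\sum_{t<n^2}\PP_t(r)\le Cr\log n$.
\end{proposition}

\proof
We may assume that $r$ is an integer.

\smallskip\noindent
1. \emph{Different families.} Let $\PP^\perp_t(r)$ be the part of $\PP_t(r)$
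due to pairs of different families. Take an $i$-wave $w$ and a $k$-wave $w'$,
with $i>k$. While both live, $x_t(w)-x_t(w')$ never decreases. It increases
by $1$ when $\theta_{t+1}$ falls between the two ranges of speeds, which has
conditional probability at least $c$. So, given the past at the later of the
two births, the pair spends an expected time at most $Cr$ at distance
$\le r$. Integrating over the labels we get
\begin{equation}\label{perp}
 \E\sum_t\PP^\perp_t(r)\le Cr .
\end{equation}

\noindent
2. \emph{Rarefactions.} Let $\phi(s)=s\log(1+n^2s)$, so that
$0\le\phi'\le C\log n$ on $[0,1]$. For $0<a\le b$, the quantity
$\phi(a+b)-\phi(a)-\phi(b)$ lies between $0$ and $a+b$. It is at least
$a\log\frac32$ if $b\ge n^{-2}$. Let $\mathcal E_t$ be the sum of
$\phi(s_\alpha)$ over all rarefactions at time $t$. Then
$0\le\mathcal E_t\le C\log n$, and $\mathcal E_t$ changes in three ways.

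Cutting a fan decreases $\mathcal E_t$. A fan of size $s\ge2n^{-2}$ is cut in
its middle third with probability at least $s/6$, so the expected decrease is
at least $cs^2$.

Joining parts of two $k$-fans $\alpha,\beta$, with $x_\beta=x_\alpha+1$,
increases $\mathcal E_t$ by at most $s_\alpha+s_\beta$. This requires
$\lambda_k(u_\beta^-)\le\theta_{t+1}<\lambda_k(u_\alpha^+)$. Only fronts of
other families separate $u_\alpha^+$ from $u_\beta^-$. So the total expected
increase is at most $C\PP_t^\perp(1)$.

Finally, deaths decrease $\mathcal E_t$, while creations increase it by at
most $C\log n$ over all times. The fans with $s<2n^{-2}$ have
$\sum s^2\le2n^{-2}$ at each time. Using \eqref{perp}, we conclude that
$$
 \E\sum_{t<n^2}\ \sum_{\text{rarefactions}}s_\alpha^2\le C\log n .
$$
Partition $\mathbb Z$ into intervals $I$ of $r$ nodes, and let
$\mathcal R_t(I)$ be the total size of the rarefactions in $I$. By the
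Cauchy--Schwarz inequality,
\begin{equation}\label{rar}
 \E\sum_{t<n^2}\sum_I\mathcal R_t(I)^2\le Cr\log n .
\end{equation}

\noindent
3. \emph{One GNL family.} Identify the $k$-waves alive at time $t$, in their
order, with an interval of length at most $1$. For $\xi<\xi'$ in this
interval, let $d(\xi,\xi')\ge0$ be the distance between the two nodes. Define
\begin{equation}\label{psi}
 \Psi_t\doteq\iint_{\xi<\xi'}
 \frac{\big(r-d(\xi,\xi')\big)_+}{\xi'-\xi+n^{-2}}\,d\xi\,d\xi' .
\end{equation}
Then $0\le\Psi_t\le Cr\log n$. Inserting or removing an interval of waves of
length $a$ changes $\Psi_t$ by at most $Cra\log n$. This is clear for the
pairs with a member in the interval. For a pair on opposite sides of it, at
distances $y,y'$ from its ends, the integrand changes by at most
$ra(y+y'+n^{-2})^{-2}$. Thus births and deaths change $\Psi_t$ by at most
$Cr\log n$ in total.

It remains to study the motion \eqref{move}. Let $E_t$ be the set of pairs
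$\xi<\xi'$ with $d\le r$ that do not lie in one shock. The pairs of
$k$-fronts contribute exactly $2|E_t|$ to $\PP_t(r)$. Outside $E_t$, the
numerator in \eqref{psi} does not change. For a pair in $E_t$ with speeds
$\lambda,\lambda'$, its expected change is at least
\begin{equation}\label{drift}
 \tfrac12(\lambda-\lambda')_+-\tfrac32(\lambda'-\lambda)_+ .
\end{equation}
Let $\mathcal R(\xi,\xi')$ be the measure of the rarefaction waves of the
$k$-th family between $\xi$ and $\xi'$. Let $\mathcal T(\xi,\xi')$ be the
total strength of the fronts of other families between them. The speed of a
shock of size $s$ lies between the values of $\lambda_k$ on its two sides, at
distance at least $|s|/3$ from each. Hence
$$
 \lambda-\lambda'\ge\tfrac13(\xi'-\xi)-\tfrac43\mathcal R(\xi,\xi')
 -C\mathcal T(\xi,\xi'),
$$
and \eqref{drift} is at least
$\frac16(\xi'-\xi)-2\mathcal R-C\mathcal T$.

For any $\xi_0$ and any set $A\subset\{\xi<\xi_0<\xi'\}$ one has
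\begin{equation}\label{tub}
 \iint_A\frac{d\xi\,d\xi'}{\xi'-\xi}\le\sqrt{2|A|},
\end{equation}
because, for given area, the integral is largest on a triangle
$\{\xi'-\xi<\text{const}\}$. The pairs of $E_t$ that enclose a front $\beta$
of another family have measure at most $V_\beta(r)^2$, where only the
$k$-fronts need be counted in $V_\beta$. So the term $\mathcal T$ costs at
most $C\PP_t^\perp(r)$. The pairs that enclose a rarefaction wave located in
$I$ belong to the set $E_t^I\subset E_t$ of pairs whose left member is in $I$
or in the preceding interval. Since $\sum_I|E_t^I|\le2|E_t|$, the term
$\mathcal R$ costs at most
$$
 C\sum_I\mathcal R_t(I)\,|E_t^I|^{1/2}
 \le\tfrac1{24}|E_t|+C\sum_I\mathcal R_t(I)^2 .
$$
The term $\frac16(\xi'-\xi)$ gives at least $\frac1{12}(|E_t|-n^{-2})$.
Therefore the motion changes $\Psi_t$, in conditional mean, by at least
$$
 \tfrac1{24}|E_t|-n^{-2}-C\sum_I\mathcal R_t(I)^2-C\PP_t^\perp(r).
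$$
Summing over $t<n^2$, and using \eqref{perp} and \eqref{rar}, we get
$\E\sum_t|E_t|\le Cr\log n$.
\qed

Next we measure how fronts split and merge in the step from $t$ to $t+1$. Let
$\mathcal I_t$ be the sum of $s_\alpha$ over the fans that are cut, plus the
sum of $\min\{|s_\alpha|,|s_\beta|\}$ over the pairs of distinct fronts of
one family that send waves to the same node.

\begin{lemma}\label{merge}
One has $\ \E\sum_{t<n^2}\mathcal I_t\le C\log n$.
\end{lemma}

\proof
A fan is cut with probability at most $Cs_\alpha$. Two $k$-fronts with
$x_\beta=x_\alpha+1$ send waves to the same node only if $\theta_{t+1}$ lies
between the smallest speed of $\beta$ and the largest speed of $\alpha$. The
length of this interval is at most $C$ times the strength of the fronts
between them, plus $C(|s_\alpha|+|s_\beta|)$ if the family is GNL. Hence
$\E[\mathcal I_t\,|\,\F_t]\le C\PP_t(1)$, and Proposition \ref{near} applies.
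\qed

\section{Wave tracing and prediction of the speeds}\label{sec:pred}

For a front $\alpha$ we introduce the maximal function
$$
 M_\alpha\doteq\max\Big\{\frac nr\,V_\alpha(r):\
 r=1,2,4,\dots,\ \ r\le6n\Big\}.
$$

\begin{proposition}\label{pred}
Let the wave $w$ lie in the front $\alpha$ at time $t_0$. There are numbers
$\bar\lambda_t(w)\in[0,1]$, $t_0\le t<t_0+3n$, which are measurable functions
of $w,\theta_1,\dots,\theta_{t_0}$, with the following properties. All of
them, and also the speeds $\lambda_t(w)$ while $w$ lives, are within
$CM_\alpha$ of $\lambda_{t_0}(w)$. Moreover
\begin{equation}\label{predest}
 \E\Big[\sum_{\substack{t_0\le t<t_0+3n\\ w\in W_t}}
 |\lambda_t(w)-\bar\lambda_t(w)|\ \Big|\ \F_{t_0}\Big]
 \le C\big(nM_\alpha^2+\zeta M_\alpha\big).
\end{equation}
\end{proposition}

\proof
We condition on $\F_{t_0}$ and move the origin to $(t_0,x_\alpha)$. Let $k$
be the family of $w$, and write $M=M_\alpha$, $V=V_\alpha(3n)$,
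$\lambda^0=\lambda_0(w)$.

Up to time $3n$, the history of $w$ depends only on the initial fronts with
$|x_\beta|\le3n$. We keep only these, extending the datum by constants. For
the rest of the proof we work with the Glimm solution of this truncated
datum, for the same samples. For every $r\ge1$, the companions of $\alpha$ in
$[-r,r]$ now have total strength at most $2Mr/n$. In particular $V\le6M$.
Every approaching pair contains a companion of $\alpha$, so $Q_0\le CV$.
Hence the created and the deleted waves have measure at most $CV$.

Let $\mathcal G$ be the event in Lemma \ref{conc}(c), and put
$R=C_0(nV+\zeta)$ with $C_0$ large. On $\mathcal G$, a wave whose speed stays
within $\OL(V)$ of a constant remains within $R/2$ of the corresponding
straight line. This follows from \eqref{move}, by comparison with two
constant speeds.

We shall show that $|\lambda_t(w)-\lambda^0|\le CV$ while $w$ lives. We shall
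also find predictions such that, on $\mathcal G$,
\begin{equation}\label{goal}
 \sum_{t<3n,\ w\in W_t}|\lambda_t(w)-\bar\lambda_t(w)|\le CMR+\Theta,
\end{equation}
where $\Theta\ge0$ and $\E\Theta\le CV$. This is enough. Indeed, projecting
$\bar\lambda_t(w)$ onto $[\lambda^0-CV,\lambda^0+CV]\cap[0,1]$ preserves
\eqref{goal}, and makes the sum at most $CnV$ outside $\mathcal G$.

\medskip\noindent
\textbf{Case 1: the $k$-th family is GNL.}
We consider only times at which $w$ lives. If $\alpha$ is a shock, we call
\emph{weak} all waves except those of $\alpha$. If $\alpha$ is a rarefaction,
we call all waves weak. The weak waves have measure at most $CV$, and the
other living waves lie in the front containing $w$. So the states to the left
and to the right of this front are within $CV$ of $u_\alpha^-$ and
$u_\alpha^+$, respectively. In particular $|\lambda_t(w)-\lambda^0|\le CV$.

Any two waves are counted in $D$ at most once. Indeed, after that they have
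crossed, or lie in one shock, or one of them is dead. Therefore
\begin{equation}\label{second}
 \sum D\le CV^2\quad\text{over the nodes at which only weak waves arrive.}
\end{equation}
This includes every node other than that of $w$. It includes all nodes if
$\alpha$ is a rarefaction.

We call an $i$-wave \emph{incoming from the left} if $i>k$ and its node is to
the left of $x_t(w)$. We call it \emph{incoming from the right} if $i<k$ and
its node is to the right of $x_t(w)$. If $\alpha$ is a shock, we also allow
$i=k$ in both definitions. A \emph{class} $\mathfrak c$ of incoming waves is
a choice of family and side. An incoming wave \emph{hits} when it arrives at
the same node as $w$. A wave that is not incoming never becomes so, and thus
each wave hits at most once. Let $H_{\mathfrak c}(t)$ be the signed measure
of the waves of class $\mathfrak c$ that have hit by time $t$. We claim that
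\begin{equation}\label{lin}
 \lambda_t(w)=\lambda^0+\sum_{\mathfrak c}a_{\mathfrak c}H_{\mathfrak c}(t)
 +\OL(V^2),
\end{equation}
with bounded coefficients $a_{\mathfrak c}$ depending only on $u_\alpha^\pm$.

Consider a step in which $w$ belongs to the group $s''$; the other case is
symmetric. Then $s'_i=0$ for $i<k$. Suppose first that $\alpha$ is a shock,
so that the waves of $s'$ are exactly those which hit. The new speed of $w$
is a $C^2$ function of $s'$, $s''$ and the left state of $s''_k$. It equals
the old speed when $s'=0$. The arguments of this function are within $CV$ of
those that describe $\alpha$ alone. So the speed changes by a fixed linear
function of $s'$, plus $\OL(V|s'|)$.

Suppose next that $\alpha$ is a rarefaction. The speed of $w$ changes as the
value of $\lambda_k$ at the right state of the $k$-th group does, up to
$\OL(D)$. By \eqref{glimm}, this change is
$$
 -\sum_{i>k}(\nabla\lambda_k\cdot r_i)(u_\alpha^-)\,s'_i
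 +\OL\Big(V\sum_{i>k}|s'_i|+D\Big).
$$
The waves that hit have total measure $\OL(V)$. Summing over the steps, and
using \eqref{second} for a rarefaction, we obtain \eqref{lin}.

Now fix a class, say the $i$-waves on the left, and drop the index
$\mathfrak c$. Put $\gamma=\lambda_i(u_\alpha^-)-\lambda^0$. Then
$0<\gamma<1$; for $i=k$ this is the Lax inequality. Let $A_t$ be the set of
initial waves of the class with $|x_0|\le\gamma t$, and let $\bar H(t)$ be
its signed measure. Let $\kappa$ be the image, under $|x_0|$, of the measure
on the initial waves of the class. We claim that, on $\mathcal G$,
\begin{equation}\label{count}
 |H(t)-\bar H(t)|\le C\kappa\big([\gamma t-2R,\gamma t+2R]\big)+CV^2 .
\end{equation}

By \eqref{second}, the waves created or deleted while incoming have measure
$\OL(V^2)$. The same holds for the waves cancelled against such created ones.
We disregard all of these. Until an initial wave hits or dies, its distance
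from $w$ at time $\tau$ differs from $|x_0|-\gamma\tau$ by at most $R$. So it
has not hit by time $t$ if $|x_0|>\gamma t+R$. If $|x_0|<\gamma t-R$, it has
hit or has been cancelled on the way. Two initial waves that cancel each
other on the way have opposite signs, and start at most $2R$ apart. Such a
pair contributes nothing to $H(t)$. It contributes nothing to $\bar H(t)$
either, unless exactly one member is in $A_t$. In that case both members have
$|x_0|$ within $2R$ of $\gamma t$. This proves \eqref{count}.

A given point lies in the interval in \eqref{count} for at most
$C\min\{n,R/\gamma\}$ times $t<3n$. Also,
$\kappa([0,3n\gamma+2R])\le CM(\gamma+R/n)$. Hence
$$
 \sum_t|H(t)-\bar H(t)|\le
 CM\Big(\gamma+\frac Rn\Big)\min\Big\{n,\frac R\gamma\Big\}+CnV^2\le CMR .
$$
By \eqref{lin}, the predictions
$\bar\lambda_t(w)=\lambda^0+\sum a_{\mathfrak c}\bar H_{\mathfrak c}(t)$
satisfy \eqref{goal} with $\Theta=0$.

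\medskip\noindent
\textbf{Case 2: the $k$-th family is LD.}
Here the other contacts of the family need not be weak, so we linearize
around all of them. Choose coordinates $(p,z)\in\R^{N-1}\times\R$ in which
$r_k=\partial_z$ and $p(u_\alpha^-)=0$. Then $\lambda_k$ depends only on $p$.
The set $X$ of all waves of the other families has measure at most $CV$.
Hence all states satisfy $|p|\le CV$, and all $k$-waves have speed
$\lambda^0+\OL(V)$.

Define the matrix $B(p,z)$ by $Dp\,DF=B\,Dp$. It has eigenvalues $\lambda_i$
and eigenvectors $Dp\,r_i$, for $i\ne k$. Let $z_0$ be a mollification of
$z(u^0(\cdot))$ at scale $1$, and put $B_0(\xi)=B(0,z_0(\xi))$. Let $\bar p$
solve the linear problem
$$
 \partial_\tau\bar p+B_0(x-\lambda^0\tau)\,\partial_x\bar p=0,
 \qquad \bar p(0,\cdot)=p(u^0).
$$
Our prediction is
$$
 \bar\lambda_t(w)=\lambda^0+\nabla_p\lambda_k(0)\cdot
 \int_t^{t+1}\!\!\int_0^1\bar p(\tau,\xi+\lambda^0\tau)\,d\xi\,d\tau .
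$$

Let $\kappa$ now be the image, under $x_0$, of the measure on the initial
$k$-waves. Two facts hold on $\mathcal G$.
\begin{enumerate}
\item[(A)] Each wave of $X$ spends $\OL(R)$ steps within distance $\OL(R)$ of
any given line $x=\xi+\lambda^0t$.
\item[(B)] If $\beta$ is a front at time $t$, and
$|x_\beta-\lambda^0t-\xi|\le R$, then
$$|z(u_\beta^-)-z_0(\xi)|\le CV+C\kappa\big([\xi-4R,\xi+4R]\big).$$
\end{enumerate}
For (A), compare with a constant speed lying between the ranges of the two
families. For (B), note that $z(u_\beta^-)-z(u^0(-\infty))$ equals, up to
$\OL(V)$, the signed measure of the living $k$-waves that precede $\beta$.
The same is true at time $0$. The created waves, the deleted waves, and those
cancelled against created ones have measure $\OL(V)$. Every initial $k$-wave
stays within $R/2$ of the line $x_0+\lambda^0t$. So two of them that cancel
start at most $R$ apart. Now (B) follows in the same way as \eqref{count}.

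For $w'\in X$, let $d_t(w')$ be $Z_t(w')$ truncated to $[-3\zeta,3\zeta]$.
Let $X'\subset X$ be the set of waves for which the truncation is active at
some time $t\le3n$. Lemma \ref{conc}(b), applied from the birth of each wave,
gives $\E|X'|\le Cn^{-10}V$. Taking $\Phi=p$ in Section \ref{sec:pre}, set
$$
 y_\tau=x_t-d_t+(\tau-t)\lambda_t,\qquad q(\tau,\cdot)=\Phi_t[y_\tau],
 \qquad t\le\tau<t+1 .
$$
Only the waves of $X$ enter here, since $\rho_t=0$ on $k$-waves. We estimate
the mass, for $0<\tau<3n$, of the measure
$$
 \nu\doteq\partial_\tau q+B_0(x-\lambda^0\tau)\,\partial_xq .
$$
Outside $X'$, the paths $y_\tau$ are continuous. On $X'$, their jumps are at
most $2$. By Lemma \ref{rep}, the integer times therefore carry a mass at
most $C\zeta V+Cn|X'|$. Between them,
$$
 \nu=\int_{X\cap W_t}\big(B_0(\xi)-\lambda_t(w')\big)\rho_t(w')\,
 \delta_{y_\tau(w')}\,dw',\qquad \xi=y_\tau(w')-\lambda^0\tau .
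$$
If $w'$ lies in the front $\beta$, then
$(B(u_\beta^-)-\lambda_t(w'))\rho_t(w')=\OL(|s_\beta|)=\OL(V)$. By (B), the
vector in the integrand is at most $CV+C\kappa([\xi-4R,\xi+4R])$. Integrating
in time with the help of (A), we find that on $\mathcal G$
\begin{equation}\label{mass}
 \|\nu\|\le C\big(nV^2+RV+n|X'|\big)\le C\big(RV+n|X'|\big).
\end{equation}

Put $\psi(\tau,\xi)=(q-\bar p)(\tau,\xi+\lambda^0\tau)$. This function is
bounded and vanishes at $\tau=0$. Let $l_i(\xi)$ be the unit left
eigenvectors of $B_0(\xi)-\lambda^0$, with eigenvalues $c_i(\xi)$, so that
$|c_i|\ge c$. The components $\psi_i=l_i\cdot\psi$ satisfy
$$
 \partial_\xi\psi_i+c_i^{-1}\partial_\tau\psi_i
 =c_i^{-1}\,l_i\cdot\nu+l_i'\cdot\psi .
$$
The characteristics of this equation are translates of each other in $\tau$.
Integrating along them, we see that
$J\doteq\mathrm{ess\,sup}_\xi\int_0^{3n}|\psi(\tau,\xi)|\,d\tau$ satisfies
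$$
 J\le C\|\nu\|+CJ\sum_i\int|l_i'|\,d\xi\le C\|\nu\|+C\delta J .
$$
Hence $J\le C\|\nu\|$ if $\delta$ is small.

Finally, let $t\le\tau<t+1$ and $0\le\xi\le1$. The difference between
$p(U_t(w))$ and $q(\tau,\xi+\lambda^0\tau)$ is at most $C$ times the measure
of the waves of $X\cap W_t$ within $\OL(R)$ of $\lambda^0t$. By (A), the sum
of these measures over $t$ is $\OL(RV)$. Since
$\lambda_t(w)=\lambda^0+\nabla_p\lambda_k(0)\cdot p(U_t(w))+\OL(V^2)$, the
bound on $J$ and \eqref{mass} give \eqref{goal}, with $\Theta=Cn|X'|$.
\qed

\section{Conclusion of the proof of Theorem \ref{main}}\label{sec:end}

In Steps 1--3 we prove that, for the sequence of Section \ref{sec:seq},
\begin{equation}\label{epoch}
 \E\max_{t\le n^2}\|u^t-S_tu^0\|_{L^1}\le C\zeta\log^2n
 \le C\sqrt n\,\log^{5/2}n .
\end{equation}

\subsubsection*{Step 1.}
We construct functions $Y_t(w)$, $0\le t\le n^2$, such that, with
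$\eta=C_1\zeta$ for a large constant $C_1$,
\begin{equation}\label{Y}
 |Z_t(w)-Y_t(w)|\le\eta,\qquad
 \E\int_W\sum_{t<n^2}|Y_{t+1}-Y_t|\,dw\le C\zeta\log^2n .
\end{equation}

At any time, $\sum_\alpha|s_\alpha|M_\alpha\le\sum_r(n/r)\PP_t(r)$, where $r$
runs over the powers of $2$ up to $6n$. By Proposition \ref{near}, the
expected sum of this quantity over $t<n^2$ is at most $Cn\log^2n$. We can
therefore choose deterministic times $t_b\in B_{b-1}$, $1\le b\le n-2$, with
\begin{equation}\label{sumM}
 \sum_b\E\sum_{\alpha\text{ at time }t_b}|s_\alpha|M_\alpha\le C\log^2n .
\end{equation}

Let $w$ lie in the front $\alpha$ at time $t_b$. Let $\bar\lambda_t(w)$ be
the predictions made at that time; they are defined on $B_b\cup B_{b+1}$.
Omitting $w$ from the speeds, set
\begin{align*}
 A_b(w)&\doteq\sum_{\tau\in B_b,\ w\in W_\tau}\Big[e_\tau(\lambda_\tau)
   -\frac1n\sum_{t\in B_{b+1}}(\Pi e_\tau)(\bar\lambda_t)\Big],\\
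 A'_b(w)&\doteq\sum_{t\in B_{b+1},\ w\in W_t}
   \big[g_{b+1}(\lambda_t)-g_{b+1}(\bar\lambda_t)\big].
\end{align*}
Put $A_b=A_b'=0$ if $w\notin W_{t_b}$. We call $b$ \emph{regular} for $w$ if
$w$ lives throughout $B_{b-1}\cup B_b\cup B_{b+1}$. If $b$ is regular and
$g_{b+1}=h_{b+1}$, then \eqref{defh} gives
\begin{equation}\label{ident}
 \sum_{\tau\in B_b}e_\tau(\lambda_\tau)
 +\sum_{t\in B_{b+1}}g_{b+1}(\lambda_t)=A_b+A'_b .
\end{equation}

Given $\F_\tau$, each bracket in $A_b$ is a function of $\theta_{\tau+1}$
minus its mean. This function is bounded by $1$, and vanishes unless
$|\theta_{\tau+1}-\lambda_{t_b}|\le CM_\alpha+1/m$. So the brackets are
martingale differences, with variance at most $C(M_\alpha+1/m)$. By
\eqref{sumM},
\begin{equation}\label{A}
 \int\sum_b\E A_b^2\,dw\le C\big(n\log^2n+n^2/m\big)\le C\zeta^2\log n .
\end{equation}
Since $\omega$ is concave, Jensen's inequality and \eqref{predest} give
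$$
 \E\big[|A'_b|\,\big|\,\F_{t_b}\big]\le
 n\,\omega\Big(CM_\alpha^2+C\frac{\zeta M_\alpha}n\Big)
 \le C\frac{nM_\alpha}{\sqrt m}+C\zeta M_\alpha\le C\zeta M_\alpha .
$$
Consequently
\begin{equation}\label{A'}
 \int\sum_b\E|A'_b|\,dw\le C\zeta\log^2n .
\end{equation}

We now round the martingale $\mathcal A_b=A_1+\dots+A_b$. Put
$\widehat{\mathcal A}_0=0$. Let $\widehat{\mathcal A}_b=\mathcal A_b$ if
$|\mathcal A_b-\widehat{\mathcal A}_{b-1}|>\zeta$, and
$\widehat{\mathcal A}_b=\widehat{\mathcal A}_{b-1}$ otherwise. Then
$|\widehat{\mathcal A}_b-\mathcal A_b|\le\zeta$. The nonzero increments of
$\widehat{\mathcal A}$ exceed $\zeta$ in absolute value, and are increments
of $\mathcal A$ between successive stopping times. Hence
\begin{equation}\label{round}
 \E\sum_b|\widehat{\mathcal A}_b-\widehat{\mathcal A}_{b-1}|
 \le\frac1\zeta\sum_b\E A_b^2 .
\end{equation}

Call $w$ \emph{exceptional} if $g_b\ne h_b$ for some $b\le n$, or if a
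partial sum of the terms $e_\tau(\lambda_\tau(w))$, started at the beginning
of a block and contained in it, exceeds $\zeta$ in absolute value. By Lemma
\ref{conc}, the exceptional waves have expected measure at most $2n^{-9}$.
For them we take $Y=Z$, whose variation is at most $n^2$. For the other waves
we take
$$
 Y_t\doteq\sum_{b\text{ regular},\ (b+2)n\le t}
 \big(\widehat{\mathcal A}_b-\widehat{\mathcal A}_{b-1}+A'_b\big).
$$
The regular indices form an interval. So $Y_t$ differs by at most $2\zeta$
from the sum of \eqref{ident} over the same $b$. That sum differs from $Z_t$
by a bounded number of sums of terms $e_\tau(\lambda_\tau)$ or
$g_b(\lambda_\tau)$ within one block, and each of these is at most $\zeta$.
This proves the first bound in \eqref{Y}. The second follows from
\eqref{A}--\eqref{round}.

\subsubsection*{Step 2.}
Fix the samples, and put
$$
 \Gamma\doteq\eta+\eta\sum_{t<n^2}\mathcal I_t+\sum_{t<n^2}\PP_t(3\eta)
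 +\int_W\sum_{t<n^2}|Y_{t+1}-Y_t|\,dw .
$$
By Proposition \ref{near}, Lemma \ref{merge} and \eqref{Y}, we have
$\E\Gamma\le C\zeta\log^2n$. We construct corrected positions $\hat y_t$ on
$W_t$ that are nondecreasing along each LD family, and satisfy
\begin{equation}\label{haty}
 |\hat y_t-x_t|\le\eta,\qquad
 \sum_{t<n^2}\int_{W_t\cap W_{t+1}}
 |\hat y_{t+1}-\hat y_t-\lambda_t|\,dw\le C\Gamma .
\end{equation}
The function $y^*_t=x_t-Z_t+Y_t$ has increments $\lambda_t+Y_{t+1}-Y_t$. So
for the GNL families we can take $\hat y=y^*$.

For an LD family $k$, let $\Lambda_t(x)=\int_0^1\lambda_k(u^t(x+\xi))\,d\xi$.
This function has Lipschitz constant less than $1$. Since $\lambda_k$ does
not jump across $k$-contacts, a wave $w$ in the $k$-front $\alpha$ satisfies
\begin{equation}\label{Lam}
 |\Lambda_t(x)-\lambda_t(w)|\le CV_\alpha(3\eta)
 \qquad\text{if }|x-x_\alpha|\le\eta .
\end{equation}
Put $\hat y_0=x_0$. For a surviving wave, let $\hat y_{t+1}$ be the point of
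$[x_{t+1}-\eta,x_{t+1}+\eta]$ nearest to $\hat y_t+\Lambda_t(\hat y_t)$. For
a new wave, let it be the larger of $x_{t+1}-\eta$ and the supremum of
$\hat y_{t+1}$ over the surviving $k$-waves that precede it. These rules
preserve the monotonicity and the first bound in \eqref{haty}.

Write $\hat y_{t+1}=\hat y_t+\Lambda_t(\hat y_t)+\pi_t$. The interval onto
which we project contains $y^*_{t+1}$. Therefore
\begin{align*}
 |\pi_t|+|\hat y_{t+1}-y^*_{t+1}|
 &=|\hat y_t+\Lambda_t(\hat y_t)-y^*_{t+1}|\\
 &\le|\hat y_t-y^*_t|+|\Lambda_t(\hat y_t)-\lambda_t|+|Y_{t+1}-Y_t| .
\end{align*}
At birth $|\hat y-y^*|\le2\eta$. Summing over the life of the wave,
integrating in $w$ and using \eqref{Lam}, we obtain \eqref{haty}.

\subsubsection*{Step 3.}
For a front $\alpha$ at time $t$, let $y_\alpha$ be the mean of $\hat y_t$
over its waves. Let $\mu_\alpha$ be the mean of $\lambda_t$ over its waves if
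the family is GNL, and let $\mu_\alpha=\Lambda_t(y_\alpha)$ if it is LD. In
all cases
\begin{equation}\label{mu}
 |\mu_\alpha-\lambda_t(w)|\le CV_\alpha(3\eta)\qquad\text{for $w$ in }\alpha .
\end{equation}
For $t\le\tau<t+1$ define
$$
 v(\tau,x)\doteq u^0(-\infty)+\sum_\alpha(u_\alpha^+-u_\alpha^-)\,
 \one_{\{y_\alpha+(\tau-t)\mu_\alpha\le x\}} .
$$
This function has small total variation, and
$\|v(t)-u^t\|_{L^1}\le C\eta$ at integer times.

We apply \eqref{errf} on $[t,t+1[$. We may assume that no two jump lines
coincide: shift them by small amounts that increase with the order of the
fronts, and let the shifts tend to zero at the end. The states of $v$ at the
jump $\alpha$ are $u_\alpha^\mp+\mathbf e$. Here $\mathbf e$ is a signed sum
of the jumps $\beta$ whose order relative to $\alpha$ has been reversed. Such
fronts satisfy $|x_\beta-x_\alpha|\le3\eta$. They are companions of $\alpha$,
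because each LD family keeps its order. So
$|\mathbf e|\le CV_\alpha(3\eta)$, and \eqref{local} and \eqref{mu} give
\begin{equation}\label{flow}
 \|v((t+1)-)-S_1v(t)\|_{L^1}\le C\PP_t(3\eta).
\end{equation}

We estimate the jump of $v$ at time $t+1$ by \eqref{rep1}, with $\Phi$ the
identity and $\eta+1$ in place of $\eta$. By \eqref{rep2}, the last term
there sums over $t$ to at most $C\eta$. The other term is $C$ times
\begin{equation}\label{jump}
 \sum_{\alpha,\beta}|\alpha\cap\beta|\;|y_\beta-y_\alpha-\mu_\alpha|,
\end{equation}
where $\alpha$ and $\beta$ are the fronts at times $t$ and $t+1$, viewed as
sets of waves. Let $E=\alpha\cap\beta$. The oscillation of $\hat y_t$ on
$\alpha$ is at most $2\eta$, and so
$$
 \Big|\int_E(y_\alpha-\hat y_t)\,dw\Big|
 \le2\eta\min\big\{|E|,|\alpha\setminus E|\big\}.
$$
The same holds for $\beta$ and $\hat y_{t+1}$. If $\alpha$ is not cut, then
$\alpha\setminus E$ consists of dying waves. If $\beta$ receives waves from
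only one front, then $\beta\setminus E$ consists of new waves. The remaining
cases are accounted for in $\mathcal I_t$. Thus the sum of all these minima
is at most $C\mathcal I_t+C|W_t\triangle W_{t+1}|$. By \eqref{haty} and
\eqref{mu}, the sum of \eqref{jump} over $t<n^2$ is at most $C\Gamma$.

Together with \eqref{flow} and the Lipschitz continuity of $S$, this gives
$\|u^t-S_tu^0\|_{L^1}\le C\Gamma$ for all $t\le n^2$. Hence \eqref{epoch}
holds.

\subsubsection*{Step 4.}
The sequence of Theorem \ref{main} starts with $\theta_0=0$. It continues
with independent segments, indexed by $j=1,2,\dots$. The $j$-th segment
consists of the first $4^j$ terms of the sequence of Section \ref{sec:seq}
with $n=2^j$. For the finitely many $j$ for which $n$ is not large enough, we
use independent uniform points.

By Glimm's estimates, the variation of $u^t$ stays below $C\delta$. So
\eqref{epoch} applies to each segment, conditionally on the previous ones.
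The initial sampling and the non-integer times add an error $\OL(1)$. Using
again the Lipschitz continuity of $S$, the expected maximal error up to time
$T\ge2$ is at most
$$
 C+C\sum_{4^j\le8T}2^{j/2}j^{5/2}\le CT^{1/4}\log^{5/2}T .
$$
For a general $\bar u$, apply this to the datum that equals $\bar u$ on
$[-L,L]$ and is extended by constants. Then let $L\to\infty$, using the
finite speed of propagation. Scaling back to mesh size $\eps$ yields
\eqref{new}.
\qed

\section{Sharpness of the exponents}\label{sec:low}

We prove Theorem \ref{lower}. We take $\eps=1$ and a large integer $T$. We
must find data with expected error at least $cT^{1/4}$ in case (i), and at
least $cT^{1/2}$ in case (ii). Fix $s>0$, small compared with $\delta$.
Constants may now depend on $s$.

\subsubsection*{Proof of (i).}
Let $\ell=\lfloor\sqrt{sT}/2\rfloor$ and $\gamma=s\ell/(32T)$. Given
$b\in[\frac12,\frac12+s]$, let $h$ be the number of times $1\le t\le T$ with
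$$
 \theta_t\in[b,b+\gamma]\cup[b+s/2,\,b+s/2+\gamma].
$$
The mean of $h$ over $b$ is at most $2\gamma T/s=\ell/16$. We can thus fix
$b$ so that $h\le\ell/8$ with probability at least $1/2$.

For $\sigma\in\{0,1\}^\ell$, let $\bar u$ equal $b+s$ for $x<0$, equal
$b+\gamma\sigma_i$ on $[(i-1)\ell,i\ell[$ for $1\le i\le\ell$, and equal $b$
for $x\ge\ell^2$. Since $\ell^2+\gamma T<sT/2$, the large shock absorbs all
the other waves before time $T$. By conservation, $S_T\bar u$ is a single
jump from $b+s$ to $b$, located at
$$
 X^*=\Big(b+\frac s2\Big)T+\frac{\gamma\ell}s\sum_i\sigma_i .
$$

Let $\tilde u^t$ be the Glimm solution for the datum obtained by replacing
$b+s$ with $b$. By induction, $u^t$ equals $b+s$ to the left of some node
$X_t$, and equals $\tilde u^t$ to its right. So the error at time $T$ is at
least $(s-\gamma)|X_T-X^*|$.

Fix samples with $h\le\ell/8$. At every step not counted in $h$, the node
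$X_t$ and the whole profile $\tilde u^t$ each move by $0$ or $1$,
independently of $\sigma$. At the other steps, the new value of $\tilde u$ in
a cell depends on its old values in two adjacent cells. It follows that $X_t$
lies among $h+1$ consecutive nodes that do not depend on $\sigma$. The values
of $\tilde u^t$ just to the right of these nodes depend on $2h+1$ consecutive
initial cells, hence on at most two of the $\sigma_i$. These values affect
the motion of $X_t$ at no more than $h$ steps. So $X_T$ depends on at most
$2h\le\ell/4$ of the $\sigma_i$, whose indices are determined by the samples.

Averaging over the other $\sigma_i$, we find that the mean of $|X_T-X^*|$
over $\sigma$ is at least $c\gamma\ell\sqrt\ell\ge cT^{1/4}$. By Fubini's
theorem, some $\sigma$ has expected error at least $cT^{1/4}$.
\qed

\subsubsection*{Proof of (ii).}
We make a shock split and merge again about $\sqrt T$ times, on a scale
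smaller than one cell. Each merging emits a wave of another family, at a time
that the scheme cannot detect.

\smallskip\noindent
1. \emph{The system.} Put $f=av^2-v^4$ and $g=\frac43av^3-\frac85v^5$, so
that $g_v=2vf_v$. For $(a,v,z)$ near $0$, consider
\begin{equation}\label{ex}
\begin{aligned}
 a_t+\tfrac14a_x&=0,\\
 (v-f)_t+\big(\tfrac12v-\tfrac14f\big)_x&=0,\\
 (z+v^2-g)_t+\big(\tfrac34z+\tfrac12v^2-\tfrac14g\big)_x&=0 .
\end{aligned}
\end{equation}
The three conserved quantities are analytic coordinates near $0$. In the
variables $\tau=4x-t$ and $\xi=4x-2t$, the system becomes
$$
 a_\xi=0,\qquad v_\tau+f_\xi=0,\qquad (2z+v^2)_\tau+(z+g)_\xi=0 .
$$
A slope $\sigma=d\xi/d\tau$ corresponds to the speed
$\Lambda(\sigma)=\frac12+\frac\sigma{4(1-\sigma)}$. The system is diagonal in
$(a,v,z)$, with speeds $\frac14$, $\Lambda(f_v)$ and $\frac34$. The first and
third fields are LD, and their waves change only $a$ and only $z$,
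respectively. Moreover $\mathcal M_2=\{a=6v^2\}$. In the domain $\{a>0\}$
this set consists of two hypersurfaces on which $f_{vvv}\ne0$, so (H) holds
there.

The admissible $2$-waves are those of the scalar law with flux $f(a,\cdot)$.
The variable $z$ is constant in rarefactions. Across a shock $(v^-,v^+)$ of
slope $\sigma$, it jumps by
\begin{equation}\label{zjump}
 [z]=\frac{\sigma[v^2]-[g]}{1-2\sigma}
 =\frac2{1-2\sigma}\int_{v^-}^{v^+}
 \big(f(v)-f(v^-)-\sigma(v-v^-)\big)\,dv .
\end{equation}

Let $\ell=\lfloor\sqrt T/4\rfloor$ and $\gamma=\kappa\ell/T$, where the
constant $0<\kappa\le s$ will be chosen small. We take $a=s^2+\varpi$, with
$|\varpi|\le4\gamma$. Then
$$
 f(v)-f(\pm s)=(s^2-v^2)(v^2-\varpi).
$$
The tangent from $(s,f(s))$ to the convex part of the graph touches it at
$v_0=\varpi/(2s)+\OL(\gamma^2)$. So the jump $(-s,s)$ is an admissible shock
of slope $0$ if $\varpi<0$. If $\varpi>0$, it is resolved into a shock
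$(-s,-v_0)$, a rarefaction, and a shock $(v_0,s)$. For $v=\OL(\gamma)$ with
$v\ge v_0$, the shocks $(v,s)$ and $(-s,-v)$ are admissible. Their slopes are
$\pm\varpi s+\OL(\gamma^2)$.

\smallskip\noindent
2. \emph{The exact solutions.} Let $j\in\{1,\dots,\ell\}$ and
$\beta\in[\frac14,\frac34]$. Define $\bar u_{j,\beta}$ by
$v=s\,\mathrm{sgn}\,x$, $z=0$, and
$$
 \varpi=\beta\gamma\ \text{ on }\bigcup_{0\le i<\ell}
 [\,j+2i\ell,\ j+(2i+1)\ell\,[\,,\qquad \varpi=-\gamma\ \text{ elsewhere.}
$$
Since $\gamma\ell\le\kappa$, these data belong to $\mathcal D_\delta$. They
satisfy $a\ge s^2/2$.

In the solution, $a$ is a function of $\tau$. While $\varpi=\beta\gamma$, the
shock at $\xi=0$ opens into two shocks of slopes
$\pm\beta\gamma s+\OL(\gamma^2)$. When $\varpi$ returns to $-\gamma$, they
approach each other with slopes $\mp\gamma s+\OL(\gamma^2)$. Between them,
$v$ remains odd, continuous, increasing and $\OL(\gamma)$. They merge at
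$\xi=0$ when
$$
 \tau=4y_i+\OL(1),\qquad y_i\doteq j+(2i+1+\beta)\ell ,
$$
and then form one shock until the next cycle. The function $z$ is constant
along the lines of speed $3/4$, except for the jumps \eqref{zjump}. It varies
by $\OL(\gamma s^3)+\OL(\gamma^2)$ in each cycle.

We have thus described a weak solution of small total variation whose shocks
satisfy Liu's admissibility condition. Every such solution is a trajectory of
$S$, by the theorem of Bressan and De Lellis \cite{BDL}.

Put $x_i=\frac34T-y_i$. The line of speed $3/4$ through $(T,x)$ has crossed
the two approaching shocks if $C\le x-x_i\le\kappa\ell$. It has crossed the
merged shock if $C\le x_i-x\le\kappa\ell$. By \eqref{zjump}, on each of these
two intervals $z(T,\cdot)$ is constant up to $\OL(\gamma^2)$. The two
constants differ by twice the area of the triangle with vertices $(0,0)$ and
$(\pm s,-\gamma s^2)$, that is, by $2\gamma s^3$. Hence, for large $T$,
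\begin{equation}\label{miss}
 \int_{x_i-\kappa\ell}^{x_i+\kappa\ell}|z(T,x)-\bar z|\,dx
 \ge\kappa\ell\gamma s^3\qquad\text{for every constant }\bar z .
\end{equation}

\smallskip\noindent
3. \emph{The Glimm solutions.} Fix any sequence of samples. Put
$\lambda_\pm=\Lambda(\pm4\gamma s)$, so that
$0<\lambda_+-\lambda_-\le\gamma$. Let $h$ be the number of times
$1\le t\le T$ with $\theta_t\in[\lambda_-,\lambda_+[$. Let $\bar u_\pm$ be
Riemann data for the $2$-shocks $(-s,0)$ and $(0,s)$, with
$\varpi=-4\gamma$. Their speeds are exactly $\lambda_\pm$. At time $T$ their
computed positions differ by $h$, and their true positions by at most
$\kappa\ell$. So if $h\ge2\kappa\ell$, one of $\bar u_\pm$ has error at least
$c\kappa\ell$.

Assume now that $h<2\kappa\ell$, and consider the Glimm solution with datum
$\bar u_{j,\beta}$. By the description of the Riemann problems above, $v$
remains nondecreasing in $x$, with values in
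$\{-s,s\}\cup[-\gamma/s,\gamma/s]$. All $2$-waves then have slopes
$|\sigma|\le3\gamma s$. Let $X_t$ and $X'_t$ be the numbers of samples among
$\theta_1,\dots,\theta_t$ that are smaller than $\lambda_-$ and than $3/4$,
respectively. At time $t$, all $2$-fronts lie in the layer $[X_t,X_t+h]$. The
$1$-fronts move rigidly together, and so do the $3$-fronts.

Call $t$ \emph{active} if $t\in\{0,T\}$, or if
$\theta_t\in[\lambda_-,\lambda_+[$, or if some $1$-front lies in the layer at
time $t$. A $3$-front can be created or changed only in the layer, at an
active time. So at time $T$ all jumps of $z$ lie in the set
$$
 \mathcal B=\bigcup_{t\text{ active}}\big(X_t+X'_T-X'_t+[0,h]\big),
$$
which does not depend on $\beta$.

The position of a $1$-front relative to the layer is monotone in time. Hence
the active times form at most $2\ell+h+2$ runs of consecutive integers. The
$1$-fronts are spaced $\ell$ apart. So, for a given $t$, one of them lies in
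the layer for at most $h+1$ values of $j$. The number $A$ of active times
therefore has mean over $j$ at most $h+2+T(h+1)/\ell$. Since $X_t-X'_t$
changes by at most $1$ at each step, the $\kappa\ell$-neighborhood
$\mathcal B'$ of $\mathcal B$ has measure at most
$$
 A+(2\ell+h+2)(h+2\kappa\ell).
$$
For large $T$, the mean of this over $j$ is at most $C_2\kappa\ell^2$, where
$C_2$ is an absolute constant.

As $\beta$ varies uniformly, the points $x_i$ vary uniformly over disjoint
intervals of length $\ell/2$. So the mean number of indices with
$x_i\in\mathcal B'$ is at most $2C_2\kappa\ell$. We choose $\kappa$ so that
this is at most $\ell/2$. For every other index, the computed $z$ is constant
on the interval in \eqref{miss}. The mean error over $(j,\beta)$ is thus at
least $c\kappa\ell^2\gamma s^3\ge c\sqrt T$.

Finally, give mass $1/3$ to each of $\bar u_\pm$, and spread mass $1/3$
uniformly over the data $\bar u_{j,\beta}$. We have shown that, for every
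sequence of samples, the mean error with respect to this measure is at least
$c\sqrt T$. Fubini's theorem completes the proof.
\qed

\end{document}
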